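\documentclass{article}

\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage[shortlabels]{enumitem}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\K{\mathbb{K}}
\def\RP{\mathbb{RP}}
\def\del{\partial}
\def\eps{\varepsilon}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\TN}{TN}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[theorem]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title{Bitangent Hyperplanes and Totally Skew Embeddings in the Lowest Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that $\R^{n+c}$ contains a smooth $n$-dimensional submanifold with no bitangent hyperplane if and only if $c\leq\rho(\lceil n/2\rceil)+1$, where $\rho$ is the Radon--Hurwitz function. Consequently, a totally skew $n$-disk in $\R^{2n+1}$ exists only for $n=1$, and a totally nonparallel immersion $\R^n\to\R^{2n}$ exists only for $n\leq2$. This answers questions of Ghomi--Tabachnikov and of Harrison. We also solve the totally nonparallel immersion problem for $\R^n$ with $n=2^t+1$, by means of a fourth-order local condition.
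\end{abstract}

\section{Introduction}
All manifolds in this paper are nonempty and of positive dimension, and submanifolds and immersions are $C^\infty$. A submanifold $M^n\subset\R^N$ is \emph{totally skew} if its affine tangent spaces at distinct points are disjoint and contain no parallel lines. Ghomi and Tabachnikov \cite{GT} introduced this notion, together with the least dimension $N(M)$ in which $M$ has a totally skew embedding.

Two skew $n$-planes span an affine space of dimension $2n+1$, so $N(M)\geq2n+1$. The curve $(x,x^2,x^3)$ attains this bound. It was shown in \cite{GT} that equality is only possible for $n=1$, $3$ or $7$, and the authors asked whether there are totally skew disks
$$D^3\subset\R^7 \hspace{2em}\text{or}\hspace{2em} D^7\subset\R^{15}.$$
The problem reappears in Tabachnikov's list \cite{Tab}. Norfolk \cite{Norfolk} later found a third-order condition that makes a submanifold locally totally skew, and deduced $N(\R^n)\leq3n$, with equality for powers of $2$. That condition is only sufficient, so it cannot be used to rule out embeddings.

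There is a companion problem for \emph{totally nonparallel} immersions, in which only parallel tangent lines are forbidden. Write $\TN(M)$ for the corresponding least dimension. Harrison \cite{Harrison} proved that $\TN(\R^n)=2n$ forces $n\in\{1,2,4,8\}$, and asked whether $4$ and $8$ occur. He also proved $\TN(\R^n)\leq3n-1$, and $\TN(\R^n)\leq 3n-2$ for even $n$. His upper and lower bounds meet only for $n\leq2$.

The known lower bounds use only that the tangent spaces form a continuous family of planes in pairwise general position. In the four undecided cases such families do exist, because of quaternionic and octonionic multiplication. A negative answer therefore has to use the fact that the planes are tangent to a submanifold.

\subsection{Summary of Results}
Call a hyperplane \emph{bitangent} to $M$ if it contains the affine tangent spaces at two distinct points. A submanifold $M^n\subset\R^{2n+1}$ is totally skew exactly when it has no bitangent hyperplane. Our main result determines, for every $n$, the codimensions in which bitangent hyperplanes can be avoided. This is possible in $\R^{n+c}$ if and only if
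$$c\leq\rho(\lceil n/2\rceil)+1.$$
Necessity is proved in Section 2, with no nondegeneracy assumption on $M$. It shows that none of the four undecided cases occurs. Section 3 gives polynomial examples attaining the bound.

Section 3 also contains a fourth-order condition for totally nonparallel immersions, from which we obtain
$$\TN(\R^n)=3n-2\hspace{2em}\text{for } n=2^t+1,\quad t\geq1.$$
For example, $\TN(\R^3)=7$. Every immersion realizing one of these values violates the second-order condition of \cite{Harrison} at every point. Section 4 restates the main result for spaces of functions and records what remains open. Two topological lemmas are proved in the Appendix.

\subsection{Related Work}
The linear prototype of our bound is the theorem of Adams, Lax and Phillips \cite{ALP}: for even $n$, the largest space of real symmetric $n\times n$ matrices whose nonzero members are invertible has dimension $\rho(n/2)+1$. As in their work, the final input is Adams' solution of the vector field problem on spheres.

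The pairing of critical points that we use is due to Barannikov \cite{Bar}, and is familiar in the study of wave fronts from the work of Chekanov and Pushkar' \cite{CP}. Guerra and Tione \cite{GuT} used local homology to prove constancy of the Hessian index for gradient maps, and Lemma \ref{folds}(a) is a statement of the same kind. The quotients of sublevel sets that appear below are Conley indices.

\section{The Codimension Bound}
If $k$ is an odd multiple of $2^{4a+b}$ with $0\leq b\leq3$, its Radon--Hurwitz number is $\rho(k)=8a+2^b$. Note that $\rho(k)\leq k$.

\begin{theorem}
\label{main}
If a submanifold $M^n\subset\R^{n+c}$ has no bitangent hyperplane, then $c\leq\rho(\lceil n/2\rceil)+1$.
\end{theorem}

\begin{corollary}
\label{skew}
$N(M^n)\geq2n+2$ whenever $n\geq2$. In particular, there are no totally skew disks $D^3\subset\R^7$ or $D^7\subset\R^{15}$.
\end{corollary}

\begin{proof}
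A totally skew submanifold of $\R^{2n+1}$ has no bitangent hyperplane. Taking $c=n+1$ gives $n\leq\lceil n/2\rceil$, so $n=1$.
\end{proof}

\begin{corollary}
\label{nonpar}
$\TN(M^n)\geq2n+1$ whenever $n\geq3$. In particular, there are no totally nonparallel immersions $\R^4\to\R^8$ or $\R^8\to\R^{16}$.
\end{corollary}

\begin{proof}
Two $n$-planes in a hyperplane of $\R^{2n}$ contain parallel lines. So Theorem \ref{main} applies, with $c=n$, to a small piece of a totally nonparallel immersion in $\R^{2n}$. It gives $n\leq3$. For $n=3$, write this piece as the graph of a map $f$ on a ball. Then $\det(Df_x-Df_y)$ is nonzero on the connected space of pairs $x\neq y$, yet it changes sign when $x$ and $y$ are exchanged.
\end{proof}

To see the idea of the proof, suppose first that the second fundamental form at some point is nondegenerate in every normal direction $\eta\in S^{c-1}$. Its negative eigenspaces form a vector bundle over $S^{c-1}$ whose fibers at $\eta$ and $-\eta$ are complementary. This bundle is trivial over the equator, and that fact leads to the bound.

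In general the Hessians degenerate and there is no such vector bundle. We show that, in the absence of bitangent hyperplanes, every degeneration behaves homologically like a regular point or a fold. This is enough to construct a stable spherical fibration that takes the place of the bundle.

\subsection{Proof of the Bound}
We may assume that $c\geq2$, and that $M$ contains the graph of a smooth map $f:\overline U\to\R^c$, where $U\subset\R^n$ is an open ball. Put
$$X=U\times S^{c-1},\hspace{3em}P=\R^n\times S^{c-1}.$$
To $\pi=(\ell,\eta)\in P$ we associate the function
$$g_\pi(x)=\langle\eta,f(x)\rangle-\langle\ell,x\rangle.$$
For $p=(x_p,\eta_p)\in X$ define
$$\gamma(p)=\bigl(\nabla\langle\eta_p,f\rangle(x_p),\,\eta_p\bigr)\in P,\hspace{2em}g_p=g_{\gamma(p)},\hspace{2em}v(p)=g_p(x_p).$$
Thus the fiber $\gamma^{-1}(\pi)$ is the critical set of $g_\pi$, and $v$ records the critical values. The involution $\sigma(x,\eta)=(x,-\eta)$ satisfies $g_{\sigma p}=-g_p$.

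Two critical points of $g_\pi$ with equal values would give a bitangent hyperplane. So $(\gamma,v)$ is injective on the compact set $\overline U\times S^{c-1}$, and therefore
\begin{equation}
\label{emb}
(\gamma,v):X\to P\times\R\ \text{ is a homeomorphism onto its image.}
\end{equation}
In particular, $v$ totally orders each fiber of $\gamma$.

Call $p$ a \emph{Morse point} if $x_p$ is a nondegenerate critical point of $g_p$, that is, if $\gamma$ is a local diffeomorphism at $p$. Morse points are dense. Otherwise, for some $\eta$, the map $\nabla\langle\eta,f\rangle$ would have constant rank less than $n$ on an open set. Some $g_\pi$ would then have a curve of critical points, and it would be constant along this curve, contradicting (\ref{emb}).

Call $p$ \emph{generic} if $\gamma(p)$ is a regular value of $\gamma$. By Sard's theorem, generic points are dense as well. After shrinking $U$, we fix $\eta_0$ such that $U\times\{\pm\eta_0\}$ consists of Morse points.

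\subsubsection{Blocks and Barcodes}
A \emph{block} for $\pi\in P$ is a triple $(D,a,b)$, where $D\subset U$ is a closed round ball and $a<b$, such that
\begin{itemize}
\item $g_\pi|_{\del D}$ has no critical value in $[a,b]$, and
\item $g_\pi$ has no critical point in $D$ with value $a$ or $b$.
\end{itemize}
The block \emph{contains} $p\in\gamma^{-1}(\pi)$ if $x_p\in D$ and $v(p)\in[a,b]$. We write $D^t=D\cap\{g_\pi\leq t\}$. As usual, the quotient of a space by the empty set is obtained by adding a base point.

Every $p\in X$ is contained in a block whose ball is centered at $x_p$ and is as small as we like. Indeed, by (\ref{emb}) the level set $\{g_p=v(p)\}$ is a smooth hypersurface away from $x_p$. By Sard's theorem it is transverse to almost every sphere about $x_p$. We choose such a sphere, and then regular values $a,b$ close to $v(p)$.

We will use two standard facts of Morse theory.
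\begin{enumerate}[(M1)]
\item Being a block is an open condition on $(\pi,D,a,b)$. Under small changes of these data, $D^a$ and $D^b$ move by an ambient isotopy depending continuously on the data, because the hypersurfaces bounding them are transverse. This holds simultaneously for finitely many concentric balls and levels.
\item If a block contains only Morse points, then $D^b/D^a$ is homotopy equivalent to a pointed complex with one cell for each of them. The cells are the descending disks of a gradient-like field tangent to $\del D$. If there are just two, of consecutive indices, their incidence number is the intersection number of the descending and ascending spheres in an intermediate level \cite{Milnor}.
\end{enumerate}

Now fix a field $\K$. The groups $H_j(D^t;\K)$, with the maps induced by inclusion, determine the \emph{barcode} of $g_\pi|_D$. This is a multiset of intervals of positive length, called bars, each with a degree $j$. We need the following properties; see \cite{CEH} and \cite{CSGO}.
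\begin{enumerate}[(B1)]
\item For each $\delta>0$, only finitely many bars are longer than $\delta$. If $|g_\pi-g_{\pi'}|\leq\delta$ on $D$, there is a degree-preserving partial matching of the two barcodes that moves endpoints by at most $\delta$, and leaves unmatched only bars of length at most $2\delta$.
\item If $(D,a,b)$ is a block, then every endpoint in $[a,b]$ is the value of a point contained in the block. A Morse point of index $j$ in the block accounts for exactly one endpoint. This is either the lower end of a bar of degree $j$ or the upper end of a bar of degree $j-1$.
\end{enumerate}
Property (B1) is the stability theorem, which holds for all continuous functions on a compact polyhedron. Property (B2) follows by applying (M2) to thin blocks. Note here that, by (\ref{emb}), the value of a Morse point is an isolated critical value.

\subsubsection{Folds}
Let $R\subset X$ be the open set of points near which $\gamma$ is injective, and let $F=X-R$. The set $R$ contains the Morse points, so it is dense.

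\begin{lemma}
\label{folds}
The map $\gamma$ has the following properties.
\begin{enumerate}[(a)]
\item The Morse index extends to a locally constant function $\ind$ on $R$.
\item $F$ is a disjoint union of closed sets $F_0,\hdots,F_{n-1}$. These have pairwise disjoint open neighborhoods $W_j$ which miss $U\times\{\pm\eta_0\}$ and satisfy $\sigma W_j=W_{n-1-j}$. We have
$$W_j-F_j=W_j^-\sqcup W_j^+,$$
where the index is $j$ on $W_j^-$ and $j+1$ on $W_j^+$.
\item Each $W_j$ has a continuous involution $\iota$ which fixes $F_j$ and exchanges $W_j^-$ with $W_j^+$. For $p\in W_j^-$, the point $\iota p$ is the next point of $R$ above $p$ in its fiber. Moreover, $\sigma\iota=\iota\sigma$.
\item Each point of $W_j^-$ has a neighborhood and a radius $r$ with the following property. For $p$ in the neighborhood, let $D$ be the ball of radius $r$ about $\frac12(x_p+x_{\iota p})$. Then $(D,v(p)-\eps,v(\iota p)+\eps)$ is a block containing $p$ and $\iota p$ for all small $\eps>0$. If $p$ is generic, the two cells have incidence number $\pm1$.
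\end{enumerate}
\end{lemma}

\begin{proof}
Fix $q\in X$, a block $(D,a,b)$ containing $q$ with $D$ centered at $x_q$, and a field $\K$. Let $P_0$ be an open neighborhood of $\gamma(q)$ over which this triple remains a block. Let $\Omega\subset X$ be the set of points contained in these blocks. No such point has $x_p\in\del D$ or $v(p)\in\{a,b\}$, so $\Omega$ is open. The map $\gamma:\Omega\to P_0$ is proper.

Call $p\in\Omega$ \emph{active} if $v(p)$ is an endpoint of a bar of $g_p|_D$. Morse points are active by (B2).

\medskip
\emph{Step 1: active points.} Suppose $v(p)$ is an endpoint of a bar $I$. By (B1), for $\pi$ near $\gamma(p)$, the bars of $g_\pi$ close to $I$ and of the same degree form a finite multiset of constant size that moves continuously. Let $e(\pi)$ be the least of their endpoints near $v(p)$. By (B2) and (\ref{emb}),
$$s(\pi)=(\gamma,v)^{-1}(\pi,e(\pi))$$
is a continuous local section of $\gamma$ through $p$. Since $\dim X=\dim P$, invariance of domain shows that its image is a neighborhood of $p$. Hence $p\in R$, and all nearby points are active.

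Furthermore, $v(p)$ occurs only once as an endpoint, counting multiplicity. A second occurrence would persist for nearby $\pi$. By (B2) and (\ref{emb}) it would be the value of a point near $p$, which can only be $s(\pi)$. This contradicts (B2) when $s(\pi)$ is a Morse point.

So each active point has a unique bar, which varies continuously. Define $\ind p$ to be the degree of this bar if $v(p)$ is its lower end, and the degree plus one otherwise. This function is locally constant and agrees with the Morse index at Morse points.

\medskip
\emph{Step 2: inactive points.} If active points converge to an inactive point $p$, the lengths of their bars tend to zero. Otherwise (B1) would produce a bar of $g_p$ ending at $v(p)$.

Let $L$ be the set of active points whose bars are not contained in $[a,b]$. Since $a$ and $b$ are never endpoints, the last observation and Step 1 show that $L$ is open and closed in $\Omega$. Define $\iota$ on $\Omega-L$ by exchanging the two ends of each bar and fixing the inactive points. Then $\gamma\iota=\gamma$, and $v\iota$ is continuous. So $\iota$ is continuous by (\ref{emb}).

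Active points are dense, so every neighborhood of an inactive point contains a pair $p\neq\iota p$. Hence inactive points are not in $R$. The active points are therefore exactly those of $\Omega\cap R$, which proves (a).

\medskip
\emph{Step 3: the involution is intrinsic.} Now let $q\in F$, and let $W$ be the component of $\Omega$ containing $q$. It misses $L$ and is preserved by $\iota$. Split $W\cap R$ into the set $W^-$ of lower ends and the set $W^+$ of upper ends. By Lemma \ref{reflection} of the Appendix, $W^-$ has the homology of a retract of $W$, so it is connected. The same holds for $W^+$. The index is thus a constant $j$ on $W^-$, and is $j+1$ on $W^+$.

Let $Z$ be the set of $p'\in W\cap R$ for which there is a point $p\in W^-$ in the same fiber with
$$v(p)<v(p')<v(\iota p).$$
We claim that $Z$ is empty. It is open, because $\gamma$ has local sections through $p$ and $\iota p$.

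To see that $Z$ is closed in $W\cap R$, let $p_i'\in Z$ converge to $p'\in W\cap R$. By properness we may assume that the corresponding points $p_i$ converge to some $p\in W$. Then $v(p)\leq v(p')\leq v(\iota p)$. An equality would give $p'=p$ or $p'=\iota p$ by (\ref{emb}), and then $\gamma$ would not be injective near $p'$. So both inequalities are strict, and $p'\in Z$.

It follows that $Z$ is a union of some of the sets $W^\pm$. Over a regular value in $\gamma(W^-)$, the fiber of $\gamma|_W$ is a nonempty finite set of Morse points. Its lowest point lies in $W^--Z$, and its highest point lies in $W^+-Z$. This proves the claim.

Thus $\iota$ sends $p\in W^-$ to the next point of $W\cap R$ above it. In particular, neither $W^\pm$ nor $\iota|_W$ depends on $\K$.

\medskip
\emph{Step 4: conclusion.} The $\iota$-invariant open sets form a neighborhood basis at $q$. Choose one, $W_q\subset W$, which is small enough for the following to hold: if $p\in W_q\cap W^-$, then every point of its fiber with value in $[v(p),v(\iota p)]$ lies in $W$. This is possible by (\ref{emb}). Then $\iota p$ is the next point of $R$ above $p$.

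If $p$ is generic, the block $(D,v(p)-\eps,v(\iota p)+\eps)$ contains only $p$ and $\iota p$. Their values are joined by a bar over every field. So their incidence number is nonzero modulo every prime, and equals $\pm1$. If $W_q$ is small enough, we can translate $D$ through blocks until its center is $\frac12(x_p+x_{\iota p})$. By (M1), the incidence number remains $\pm1$. This gives (d) on $W_q$.

Let $F_j$ consist of the points of $F$ near which the indices are $j$ and $j+1$. These finitely many sets partition $F$ and are open in $F$, so they are closed in $X$. Choose disjoint neighborhoods of them that miss $U\times\{\pm\eta_0\}$, take the sets $W_q$ inside these neighborhoods, and put $W_j=\bigcup_{q\in F_j}W_q$. The local involutions agree on overlaps, by their description in terms of next points.

Finally, $\sigma$ preserves $R$, reverses the order of the fibers, and replaces $\ind$ by $n-\ind$. So $\iota$ and $\sigma\iota\sigma$ agree on $W_j\cap\sigma W_{n-1-j}$. Replacing $W_j$ by this intersection completes the proof.
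\end{proof}

\subsubsection{A Spherical Fibration}
By a \emph{spherical fibration} we mean a family of pointed spaces that is locally fiber homotopy equivalent to a product with a sphere. Let $J(Y)$ be the group of stable classes of spherical fibrations over $Y$, under fiberwise smash product, with the fiber dimension ignored. A vector bundle defines a class in $J(Y)$ by fiberwise one-point compactification. All our base spaces are Euclidean neighborhood retracts. We use three classical results.
\begin{enumerate}[(J1)]
\item A fiberwise map of spherical fibrations that is a homotopy equivalence on each fiber is a fiber homotopy equivalence \cite{Dold}. By local triviality, it is enough to check a dense set of fibers.
\item $J(Y)=[Y,BG]$ is the degree zero part of a generalized cohomology theory \cite{BV}. So it satisfies the Mayer--Vietoris property, and it takes integral homology isomorphisms to isomorphisms.
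\item If $\xi$ is the Hopf line bundle, then $k[\xi]=0$ in $J(\RP^{m-1})$ if and only if $m\leq\rho(k)$ \cite{Adams1, Adams2}.
\end{enumerate}

We now construct a spherical fibration $V$ over $R$. From here on, $\eps$ denotes a positive continuous function on the base, taken as small as needed. By (\ref{emb}) and the definition of $R$, we may assume that no other point in the fiber of $p\in R$ has value within $3\eps(p)$ of $v(p)$.

Choose a locally finite open cover $\{O_i\}$ of $R$ and radii $r_i$ with the following property. For $p$ near $\overline{O_i}$, the ball of radius $r_i$ about $x_p$ forms a block with the levels $v(p)-2\eps$ and $v(p)+\eps$. Let $D_p$ be the largest of these balls for which $p\in O_i$, and set
$$V_p=D_p^{\,v(p)+\eps}\big/D_p^{\,v(p)-2\eps}.$$
The union $V$ of these spaces is topologized as a subspace of the fiberwise quotient of the corresponding sublevel sets in $R\times\overline U$.

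To see that $V$ is a spherical fibration, fix a point of $R$. Only finitely many radii occur near it. By (M1), they give a nested sequence of quotients, which are simultaneously locally trivial. At a nearby generic point, each quotient is a homotopy sphere generated by the descending disk of $x_p$. So each inclusion in the sequence is a homotopy equivalence. Being a cofibration, it is the inclusion of a strong deformation retract. Performing these retractions in turn, from the largest space down, deforms $V$ fiberwise onto the smallest of the trivial families. Hence $V$ is a spherical fibration with fiber $S^{\ind p}$.

The same argument works over any open subset of $R$, and with any continuously varying center, as long as the balls contain $x_p$. Up to fiber homotopy equivalence, the result does not depend on the choices. Indeed, changing the levels gives equivalences by (M2) and (J1), and two systems of balls can be compared, by inclusion, with a third system of smaller balls.

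\begin{lemma}
\label{trivial}
$V$ is stably trivial over $R-(U\times\{\eta_0\})$.
\end{lemma}

\begin{proof}
Over $W_j^-$, carry out the construction with the balls of Lemma \ref{folds}(d) and the levels
$$a=v(p)-\eps,\quad m=v(p)+\eps,\quad m'=v(\iota p)-\eps,\quad b=v(\iota p)+\eps.$$
Then $V_p\simeq D_p^m/D_p^a$ and $V_{\iota p}\simeq D_p^b/D_p^{m'}$. Let $E_p$ be the mapping cone of $D_p^m/D_p^a\to D_p^b/D_p^a$. Collapsing gives fiberwise maps
\begin{equation}
\label{zigzag}
D_p^b/D_p^{m'}\longleftarrow D_p^b/D_p^{m}\longleftarrow E_p\longrightarrow\Sigma\bigl(D_p^m/D_p^a\bigr).
\end{equation}
All four families are spherical fibrations, by the argument given for $V$.

At a generic point, the left map is an equivalence because there is no critical value in $[m,m']$. The middle map is an equivalence because it collapses a cone. The degree of the right map is the incidence number, which is $\pm1$. By (J1), we conclude that $\iota^*[V]=[V]$ in $J(W_j^-)$.

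Put $K=W_j^-\cup F_j$. By Lemma \ref{reflection} and (J2), the class of $V$ over $W_j^-$ extends to $K$. Pull this extension back by the retraction $W_j\to K$ that equals $\iota$ on $W_j^+$. The resulting class in $J(W_j)$ agrees with $[V]$ on both $W_j^-$ and $W_j^+$.

By Mayer--Vietoris for $X=R\cup\bigsqcup_jW_j$, the class $[V]$ extends to $X$. The lemma follows, since $X-(U\times\{\eta_0\})$ is contractible.
\end{proof}

\subsubsection{Duality}
Put $k=\lceil n/2\rceil$, and define a $\sigma$-invariant open set
$$O=\begin{cases}
\{p\in R:\ind p=k,\ \eta_p\neq\pm\eta_0\}&\text{if }n=2k,\\
W_{k-1}&\text{if }n=2k-1.
\end{cases}$$
We also write $\xi$ for any pullback of the Hopf bundle by $p\mapsto[\eta_p]\in\RP^{c-1}$.

\begin{lemma}
\label{duality}
$k[\xi]=0$ in $J(O/\sigma)$.
\end{lemma}

\begin{proof}
In each case we define a set $Y$ of points of index $k$, a free involution $\tau$ of $Y$, a model $V_p=A_p/A_p'$ over $Y$, and maps $\mu_p:A_p\times A_{\tau p}\to\R^{2k}$. A ball that can be used for $p$ can also be used for $\tau p$, so we take $D_p$ and $\eps$ to be $\tau$-invariant.

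If $n=2k$, let $Y=O$ and $\tau=\sigma$, and put
$$A_p=D_p^{\,v(p)+\eps},\qquad A'_p=D_p^{\,v(p)-2\eps},\qquad\mu_p(y,z)=y-z.$$
Here $A_p'$ is disjoint from $A_{\tau p}$, since $g_p\geq v(p)-\eps$ on the latter.

If $n=2k-1$, let $Y=W_{k-1}^+$ and $\tau=\sigma\iota$. The function $G_p=g_p-\frac12(v(p)+v(\iota p))$ satisfies $G_{\tau p}=-G_p$. Using the second model in (\ref{zigzag}), put
$$A_p=D_p^{\,v(p)+\eps},\qquad A'_p=D_p^{\,v(\iota p)+\eps},\qquad\mu_p(y,z)=\bigl(y-z,\ G_p(y)+G_p(z)\bigr).$$
Here $G_p<0$ on $A_p'$.

In both cases $\mu_p$ has no zero on $(A_p'\times A_{\tau p})\cup(A_p\times A'_{\tau p})$, and
\begin{equation}
\label{sym}
\mu_{\tau p}(z,y)=-\mu_p(y,z).
\end{equation}
Collapse the complement of a small open ball about $0\in\R^{2k}$, whose radius is a continuous $\tau$-invariant function of $p$. This gives a fiberwise map
$$\mu_p:V_p\wedge V_{\tau p}\to S^{2k}.$$

We claim that it has degree $\pm1$. It suffices to check this at a generic point. There $V_p$ is generated by the descending disk of $x_p$, and $V_{\tau p}$ is generated by the ascending disk of $x_{\tau p}$, both taken for the function $g_p$. The degree is the signed number of zeros of $\mu_p$ on the product of these disks. For even $n$, the disks meet transversally at the single point $x_p$. For odd $n$, the zeros are the intersections of the descending and ascending spheres in the level $G_p=0$. Their signed number is $\pm1$ by Lemma \ref{folds}(d). This proves the claim.

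By Lemma \ref{trivial}, for some $l$ there are maps $\phi_p:S^{k+l}\to V_p\wedge S^l$ of degree $\pm1$ that depend continuously on $p\in Y$. Following $\phi_p\wedge\phi_{\tau p}$ by $\mu_p$ gives maps of degree $\pm1$
$$S^{k+l}\wedge S^{k+l}\longrightarrow S^{2k}\wedge S^l\wedge S^l.$$
By (\ref{sym}), this family is equivariant if $\tau$ exchanges the two copies of $S^{k+l}$, exchanges the two copies of $S^l$, and acts by $-1$ on $\R^{2k}$. Over $Y/\tau$, the exchange action on $\R^l\oplus\R^l$ defines the bundle $l(1\oplus\xi)$. So (J1) gives
$$(k+l)[\xi]=(2k+l)[\xi],$$
and hence $k[\xi]=0$ in $J(Y/\tau)$. This finishes the even case.

In the odd case, put $K=Y\cup F_{k-1}$. Lemma \ref{reflection}, applied to the manifold $O/\tau$, shows that $Y/\tau\to K/\tau$ is a homology isomorphism. So $k[\xi]=0$ in $J(K/\tau)$. The retraction $r:O\to K$ defined by $\iota$ preserves $\eta_p$ and satisfies $r\sigma=\tau r$. Pulling back by the induced map $O/\sigma\to K/\tau$ gives the result.
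\end{proof}

\subsubsection{Proof of Theorem \ref{main}}
\begin{proof}
Choose the sign of $\eta_0$ so that the index on $U\times\{\eta_0\}$ is at least $n/2$. Consider the closed set
$$C=\Bigl(\overline{\{p\in R:\ind p>n/2\}}-O\Bigr)\cup\bigl(U\times\{\eta_0\}\bigr).$$
By Lemma \ref{folds}, near any point of $X$ the index takes either one value or two consecutive values. It follows that $X-O$ is the disjoint union of $C$ and $\sigma C$.

Now restrict to a sphere $\{x\}\times S^{c-1}$. Lemma \ref{duality}, together with Lemma \ref{transfer} of the Appendix, shows that $k[\xi]=0$ in $J(\RP^{c-2})$. By (J3), we get $c-1\leq\rho(k)$.
\end{proof}

\section{Constructions}
\subsection{Sharpness of the Bound}

\begin{theorem}
\label{sharp}
If $1\leq c\leq\rho(\lceil n/2\rceil)+1$, there is a polynomial map $f:\R^n\to\R^c$ of degree at most $3$ whose graph over a neighborhood of $0$ has no bitangent hyperplane.
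\end{theorem}

\begin{proof}
Let $k=\lceil n/2\rceil$. By the Hurwitz--Radon theorem, there are $k\times k$ matrices $A_\zeta$, linear in $\zeta\in\R^{c-1}$, with $A_\zeta^TA_\zeta=|\zeta|^2I$. As in \cite{ALP}, for $\eta=(t,\zeta)\in\R^c$ put
$$H_\eta=\begin{bmatrix}tI&A_\zeta\\A_\zeta^T&-tI\end{bmatrix}.$$
This matrix is symmetric, and it is orthogonal when $|\eta|=1$.

If $n=2k$, define $f$ by $\langle\eta,f(x)\rangle=\frac12\langle H_\eta x,x\rangle$. Then each $g_\pi$ has only one critical point.

If $n=2k-1$, write $\R^{2k}=\R^n\oplus\R e$, with $e$ the last basis vector, and define
$$\langle\eta,f(x)\rangle=\tfrac12\langle H_\eta x,x\rangle+|x|^2\langle H_\eta x,e\rangle.$$
Suppose $g_\pi$ has critical points $x\pm su$ with equal values, where $|u|=1$ and $s>0$. On the line through them, $g_\pi$ is a polynomial of degree at most $3$, so it must be constant. Its cubic coefficient gives $\langle H_\eta u,e\rangle=0$. Subtracting the gradients at the two points and dividing by $2s$ shows that the $\R^n$ component of $H_\eta u$ is $O(|x|)$, uniformly in $\eta$, $u$ and $s$. Since $|H_\eta u|=1$, this is impossible for small $x$.
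\end{proof}

\subsection{Totally Nonparallel Immersions}
Corollary \ref{nonpar} says that, in dimension $2n$, nonlinear maps do no better than quadratic ones. We now show that this fails in higher codimension. Note that the graph of $f$ is totally nonparallel if and only if $Df_x-Df_y$ is injective for all $x\neq y$.

\begin{lemma}
\label{fourth}
Let $T$ and $Q$ be symmetric trilinear and $4$-linear forms on $\R^n$, and let $B:\R^n\times\R^n\to\R^m$ be symmetric and bilinear. Suppose that the equations
\begin{equation}
\label{system}
T(u,v,\cdot)=0,\hspace{2em}B(u,v)=0,\hspace{2em}Q(u,u,u,v)=0
\end{equation}
have no solution with $u\neq0$ and $v\neq0$. Then $\TN(\R^n)\leq2n+m+1$.
\end{lemma}

\begin{proof}
Let $h(x)=\frac16T(x,x,x)+\frac1{24}Q(x,x,x,x)$, and put
$$f(x)=\bigl(Dh_x,\ \tfrac12B(x,x),\ Dh_x(x)-2h(x)\bigr)\in(\R^n)^*\times\R^m\times\R.$$
The last component equals $\frac16T(x,x,x)+\frac1{12}Q(x,x,x,x)$. Setting $\alpha=T(u,v,\cdot)+Q(x,u,v,\cdot)$, we compute
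$$\frac{(Df_{x+su}-Df_{x-su})(v)}{2s}=\Bigl(\alpha,\ B(u,v),\ \alpha(x)+\frac{s^2}3Q(u,u,u,v)\Bigr).$$
If this vanishes for some $s>0$, then $\alpha$, $B(u,v)$ and $Q(u,u,u,v)$ all vanish. For $x=0$ these are the equations (\ref{system}). By compactness, they have no solution in unit vectors $u,v$ for any small $x$. So the graph of $f$ over a small ball is totally nonparallel.
\end{proof}

\begin{remark}
When $m=0$, the graph above is the classical parametrization of a Legendrian submanifold of $\RP^{2n+1}$ by a generating function. Its advantage here is that the last equation in (\ref{system}) is not symmetric in $u$ and $v$.
\end{remark}

\begin{theorem}
\label{tn}
$\TN(\R^n)\leq3n-2$ for every odd $n\geq3$.
\end{theorem}

\begin{proof}
Write $n=2d+1$, and identify $\R^n$ with the space $\mathcal P_d$ of real trigonometric polynomials
$$u=\sum_{|j|\leq d}u_jz^j,\hspace{2em}z=e^{i\theta},\hspace{2em}u_{-j}=\overline{u_j}.$$
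For a small number $\eps\geq0$, consider the plane
$$\Lambda_\eps=\{\re(\zeta z^{2d}+\eps\overline\zeta z^d):\zeta\in\C\}\subset\mathcal P_{2d}.$$
Let $Z_\eps\subset\RP^{n-1}\times\RP^{n-1}$ be the set of pairs $([u],[v])$ with $uv\in\Lambda_\eps$.

\medskip
\emph{Step 1: choice of $T$ and $B$.} Multiplication $\Lambda_0\otimes\mathcal P_d\to\mathcal P_{3d}$ is injective, and its image consists of functions of mean zero. So for small $\eps$ there is a functional $\lambda$ on $\mathcal P_{3d}$, close to the mean, which vanishes on $\Lambda_\eps\mathcal P_d$. Put $T(u,v,w)=\lambda(uvw)$.

The functionals $\lambda(w\,\cdot)$ on $\mathcal P_{2d}$, for $w\in\mathcal P_d$, form a space of dimension $n$, since this is true of the mean. They lie in the annihilator of $\Lambda_\eps$, which has dimension $2n-3$. Choose $n-3$ further functionals so as to span this annihilator, and let $B(u,v)\in\R^{n-3}$ be their values on $uv$. The first two equations of (\ref{system}) then define $Z_\eps$.

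By Lemma \ref{fourth}, it remains to find a small $\eps$ and a quartic form $q$ such that $Dq_u(v)\neq0$ on $Z_\eps$.

\medskip
\emph{Step 2: the set $Z_0$.} Up to scale and rotation of the circle, a nonzero element of $\Lambda_0$ is $\cos2d\theta$. This has finitely many factorizations $uv$ up to scale, and they all satisfy $u_dv_d\neq0$. So $Z_0$ is a finite union of rotation orbits. Let $\Gamma$ be the orbit of $(\cos d\theta,\sin d\theta)$.

Suppose that $([u],[v])\in Z_0$, and that $Dq_u(v)=0$ for every rotation-invariant quartic $q$. We claim that the pair lies in $\Gamma$. Taking $q=|u_d|^4$ shows that we may scale $v$ so that $v_d=iu_d$. We prove by downward induction on $j$ that
$$v_j=i\varphi_ju_j\quad\text{for some real }\varphi_j\leq-1,\hspace{2em}-d<j<d.$$
The coefficient of $z^{d+j}$ in $uv$ is
$$u_d(v_j+iu_j)+\sum_{\substack{a+b=d+j\\j<a,b<d}}i\varphi_bu_au_b=0.$$
If every product $u_au_b$ in the sum is zero, we can take $\varphi_j=-1$. Otherwise choose one that is nonzero. The real and imaginary parts of $u_du_j\overline{u_a}\,\overline{u_b}$ are invariant quartics, and differentiating gives
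$$u_d\overline{u_a}\,\overline{u_b}\,\bigl(v_j+i(1-\varphi_a-\varphi_b)u_j\bigr)=0.$$
So we can take $\varphi_j=\varphi_a+\varphi_b-1$, which completes the induction.

The relation $v_{-j}=\overline{v_j}$ now gives $(\varphi_j+\varphi_{-j})u_j=0$. Hence $u_j=v_j=0$ for $|j|<d$, as claimed.

Since there are finitely many orbits, one invariant quartic $q_0$ satisfies $D(q_0)_u(v)\neq0$ on the whole compact set $Z_0-\Gamma$. Fix $\delta>0$ so small that the same is true of
$$q=q_0+\delta\,u_0\im(u_d^3).$$

\medskip
\emph{Step 3: perturbing $\Gamma$.} Suppose that, along a sequence of positive $\eps\to0$, there are pairs in $Z_\eps$ with $Dq_u(v)=0$. A subsequence converges to a point of $Z_0$, which lies in $\Gamma$ by Step 2. Normalize so that $|u_d|=|v_d|=1$ and $v_d/u_d\to i$. Put $\omega=u_d$ and $r=\max_{|j|<d}(|u_j|+|v_j|)$, so that $r\to0$.

The constant term of $uv$ vanishes, which gives $v_d=i\omega+O(r^2)$. The coefficients of $z^{d+j}$ then give
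$$v_j+iu_j=O(r^2)\quad(0<|j|<d),\hspace{2em}v_0+iu_0=-i\eps\,\overline\omega^{\,3}+O(r^2).$$
Comparing the equation for $j$ with the conjugate of the equation for $-j$, we find that $u_j,v_j=O(r^2)$ for $0<|j|<d$. Hence $r=O(\eps)$, and
$$u_0=-\eps\re\omega^3+O(\eps^2),\hspace{2em}v_0=-\eps\im\omega^3+O(\eps^2).$$

By invariance, $q_0$ is a multiple of $|u_d|^4$ plus terms of degree at least two in the $u_j$ with $|j|<d$. So $D(q_0)_u(v)=O(\eps^2)$, and
$$Dq_u(v)=-\delta\eps\bigl((\im\omega^3)^2+3(\re\omega^3)^2\bigr)+O(\eps^2).$$
Since $|\omega|=1$, this is nonzero for small $\eps$, a contradiction.
\end{proof}

\begin{corollary}
\label{exact}
$\TN(\R^n)=3n-2$ when $n=2^t+1$ with $t\geq1$.
\end{corollary}

\begin{proof}
Harrison \cite{Harrison} showed that a totally nonparallel immersion $\R^n\to\R^N$ gives $n$ independent sections of $(N-n)\xi$ over $\RP^{n-1}$. For $N=3n-3$, this would force the Stiefel--Whitney class $w_{n-1}((2n-3)\xi)$ to vanish. But $\binom{2n-3}{n-1}=\binom{2^{t+1}-1}{2^t}$ is odd.
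\end{proof}

\begin{remark}
The second-order condition of \cite{Harrison} requires the second fundamental form to be a nonsingular bilinear map. In the dimensions of Corollary \ref{exact}, this cannot hold at even one point. By Hopf's construction, a nonsingular symmetric bilinear map $\R^n\times\R^n\to\R^{2n-2}$ would embed $\RP^{2^t}$ in $S^{2^{t+1}-1}$, which is impossible because $\overline w_{2^t-1}(\RP^{2^t})\neq0$. So degenerate immersions can be strictly more efficient than nondegenerate ones. This shows why it matters that Theorem \ref{main} allows arbitrary degeneracies.
\end{remark}

\section{Consequences of the Bound}
\subsection{Spaces of Functions}
The theorem of Adams, Lax and Phillips remains true when quadratic forms are replaced by arbitrary smooth functions.

\begin{theorem}
Consider linear spaces of smooth functions on an open ball in $\R^n$ in which every nonzero member has an injective gradient. The largest dimension of such a space is $\rho(n/2)+1$ for even $n$, and $1$ for odd $n$.
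\end{theorem}

\begin{proof}
Quadratic forms attain these dimensions. Conversely, take a basis of such a space as the components of $f$. Then $\gamma$ is injective, so Theorem \ref{main} applies and $R=X$. If $c\geq2$, then $X$ is connected, and the index is constant by Lemma \ref{folds}(a). Since $\ind\sigma p=n-\ind p$, the dimension $n$ must be even.
\end{proof}

\subsection{Remaining Cases}
We have not computed $N(\R^n)$ in general. Corollaries \ref{skew} and \ref{nonpar}, with the upper bounds of \cite{Norfolk} and \cite{Harrison}, leave two possibilities for the first unknown value of each invariant:
$$N(\R^3)\in\{8,9\},\hspace{3em}\TN(\R^4)\in\{9,10\}.$$
In $\R^{2n+2}$, any two tangent spaces lie in a common hyperplane. So Theorem \ref{main} gives no obstruction to totally skew embeddings in that dimension.

\section{Appendix}
We prove the two topological lemmas used in Section 2. The first is a form of a classical fact about topological reflections. It is needed because we do not know that the sets $F_j$ are tamely embedded.

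\begin{lemma}
\label{reflection}
Let $\iota$ be a continuous involution of a topological manifold $W$, with nowhere dense fixed set $F$. Suppose that $W-F$ is the disjoint union of two open sets $W^\pm$ which are exchanged by $\iota$. Then $K=W^-\cup F$ is a retract of $W$, and the inclusion $W^-\to K$ is an integral homology isomorphism.
\end{lemma}

\begin{proof}
The retraction is the identity on $K$ and $\iota$ on $W^+$. In particular, $K$ is a Euclidean neighborhood retract, so its sheaf cohomology and singular cohomology agree.

Take coefficients in a field $\K$. Let $O$ be an invariant orientable open set, and put $O^-=O\cap W^-$. The involution defines a proper retraction of $O$ onto $O-O^-$, so $H_c^*(O)\to H_c^*(O-O^-)$ is onto. By the exact sequence for compactly supported cohomology, $H_c^*(O^-)\to H_c^*(O)$ is injective. By Poincar\'e duality, so is $H_*(O^-)\to H_*(O)$.

Such sets $O$ form a neighborhood basis at any $q\in F$. Given one, choose a smaller one $O_1$ that lies in a coordinate ball inside $O$. Then $O_1^-$ is nonempty. The map $\widetilde H_*(O_1^-)\to\widetilde H_*(O^-)$ is zero, since it becomes zero in $\widetilde H_*(O)$.

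Dualizing, we see that the inclusion $i:W^-\to K$ satisfies $i_*\K=\K$ and $R^si_*\K=0$ for $s>0$. The Leray spectral sequence shows that $H^*(K;\K)\to H^*(W^-;\K)$ is an isomorphism. This holds for every field, so $i$ is an integral homology isomorphism.
\end{proof}

The second lemma is an instance of Dold's fixed point transfer \cite{Dold2}.

\begin{lemma}
\label{transfer}
Let $m\geq1$, let $C\subset S^m$ be a nonempty closed set disjoint from $-C$, and put $O=S^m-(C\cup-C)$. If $k[\xi]=0$ in $J(O/\pm)$, then $k[\xi]=0$ in $J(\RP^{m-1})$.
\end{lemma}

\begin{proof}
Choose $\eta_0\in C$. Identify $S^m-\{\pm\eta_0\}$ with $S^{m-1}\times\R$, so that the antipodal map is $(e,s)\mapsto(-e,-s)$ and $s\to+\infty$ at $\eta_0$. The projection $r:O/\pm\to\RP^{m-1}$ pulls back $\xi$ to $\xi$. So it suffices to show that $r^*$ is injective.

Choose an odd continuous function $\psi:S^m\to[-\infty,\infty]$ that equals $+\infty$ near $C$. Given $e\in S^{m-1}$, write vectors of $\R^m$ as $se+w$ with $w\perp e$. The formula
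$$([e],\,se+w)\longmapsto\bigl([e,s],\,\psi(e,s)e+w\bigr)$$
defines a map $\Sigma^m(\RP^{m-1}_+)\to\Sigma^m((O/\pm)_+)$, where points with $\psi=\pm\infty$ go to the base point. Its composition with $\Sigma^mr$ is homotopic to the identity, by interpolating linearly between $\arctan\psi$ and $\arctan s$. Hence $r^*$ is injective in every generalized cohomology theory, and (J2) applies.
\end{proof}

\end{document}
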